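# CLOSED WALKS, HIGH MOMENTS AND THE TRACY–WIDOM LAW FOR RANDOM LIFTS OF FINITE GRAPHS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the moments of order $N^{2/3}$ of the weighted adjacency matrix of a random $N$-fold covering of a finite connected graph. The graph has at least two cycles and need not be regular. We show that, outside an event of vanishing probability, these moments are determined by the closed walks that pass each edge exactly twice. It follows that the largest new eigenvalues, centered at the spectral edge of the universal cover, converge to the Airy$_1$ point process. A random covering is therefore Ramanujan with limiting probability about $0.69$ if the base is not bipartite, and about $0.83$ if it is. In particular, every finite connected graph has two-sided Ramanujan coverings of all sufficiently large degrees, and their girth can be made arbitrarily large.

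## 1 Introduction

The extreme eigenvalues of a large random matrix can be recovered from the traces of its high powers. For an $n\times n$ Wigner matrix $H$ with symmetrically distributed entries, the moment

$$
\mathbf E\,\mathrm{Tr}\,H^{2s}=\sum_{i_0,\dots,i_{2s-1}}\mathbf E\{H_{i_0i_1}\cdots H_{i_{2s-1}i_0}\} \tag{1.1}
$$

is a sum over even closed walks. Sinai and Soshnikov [SS] analyzed this sum for $s=o(n^{2/3})$. Soshnikov [So] reached $s\asymp n^{2/3}$ and deduced the universality of the Tracy–Widom law [TW]. Khorunzhiy and Vengerovsky [KV] completed the count of the walks that have vertices of large degree. Feldheim and Sodin [FS] gave another proof, based on non-backtracking walks and their diagrams.

The same question for graphs of bounded degree is tied to the existence of optimal expanders. Let $X=(V,E)$ be a finite connected graph with $|E|>|V|$. Loops and multiple edges are allowed. Each edge gives two oriented edges $e\neq\bar e$, and $o(e)$ denotes the origin of $e$. Attach independent uniform permutations $\sigma_e=\sigma_{\bar e}^{-1}$ of $[N]=\{1,\dots,N\}$ to the edges. The *random lift* $X_N$ has the vertex set $V\times[N]$ and joins $(o(e),i)$ to $(o(\bar e),\sigma_e(i))$.

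Given weights $p_e=p_{\bar e}>0$ and a real potential $(q_x)_{x\in V}$, put

$$
(A_N\psi)(x,i)=q_x\psi(x,i)+\sum_{e:\,o(e)=x}p_e\,\psi\big(o(\bar e),\sigma_e(i)\big). \tag{1.2}
$$

The choice $p=1$, $q=0$ gives the adjacency matrix. The functions with zero sum on every fibre form an invariant subspace. The eigenvalues $\lambda_1\ge\lambda_2\ge\dots$ on this subspace are called *new*. We write $\tilde A$ for the corresponding operator on the universal covering tree, and $\rho$ for the top of its spectrum.

Friedman [F1] conjectured that $\lambda_1\to\rho$ in probability for adjacency matrices, and he proved the analogous statement for random regular graphs [F2]. Bordenave [B] gave a shorter proof of the latter theorem, and Bordenave and Collins [BC] settled the conjecture for all base graphs. A quantitative approach was found in [CGTV]. Huang, McKenzie and Yau [HMY] determined the fluctuations for uniform random regular graphs. They proved the Tracy–Widom law by a resolvent analysis based on local resampling. To our knowledge, the fluctuations for a general base graph have remained open.

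A covering is *Ramanujan* if all new eigenvalues of its adjacency matrix lie in $[-\rho,\rho]$. Marcus, Spielman and Srivastava [MSS] for $N=2$, and Hall, Puder and Sawin [HPS] for all $N$, proved that loopless graphs have coverings with $\lambda_1\le\rho$. Their method controls one end of the spectrum, and it leaves the two-sided problem open for non-bipartite graphs.

We prove that for every $X$, $p$ and $q$ there is an explicit $\gamma>0$ such that

$$
\lim_{N\to\infty}\mathbf P\{\gamma N^{2/3}(\lambda_1-\rho)\le y\}=F_1(y), \tag{1.3}
$$

where $F_1$ is the GOE Tracy–Widom distribution function. If $q=0$ and $X$ is not bipartite, the two ends of the spectrum become independent. This solves the two-sided covering problem for all large $N$. The full statements are Theorem 4.2 and Corollary 4.3.

Two obstacles separate (1.3) from the method of [FS]. First, the walks are no longer even. Those that pass long stretches only once have exponentially large total weight, and their contributions must cancel. Second, with polynomially small probability the lift contains a small dense subgraph, and this event dominates every moment of order $N^{2/3}$. One has to remove it without destroying the cancellations.

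We keep the indicator of the good event inside the expectation. An edge passed once then gives a small factor unless it is *pivotal* for this event. We show that the number of pivotal edges is controlled by the number of short chains in the graph of the walk. The edges passed three or more times are handled by an operator norm estimate, which enters the count of walks through an inequality for permanents.

Several ingredients have earlier sources. The diagrams come from [FS], and the expansion in centered permutation matrices from [B, BC]. The removal of dense subgraphs goes back to [F2]. Mossel, Neeman and Sly [MNS] estimated centered products in the presence of such an indicator, for independent edges and walks of logarithmic length.

Section 2 describes the walks and proves the estimate of pivotal edges. Section 3 estimates the sums over classes of walks. Section 4 states and proves the main results, and Section 5 gives examples. The computations on the covering tree are collected in the Appendix.

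## 2 Closed walks on random lifts

Adding a constant to $q$, we may assume that $q_x>\sum_{o(e)=x}p_e$ for all $x$. Then $A_N$ and $\tilde A$ are positive. Let $D$ be the maximal degree of $X$.

We write $|F|$ for the number of edges of a graph $F$. Its *core* is its largest subgraph with all degrees at least two. A path is *non-backtracking* if no oriented edge is followed by its reverse. It is a *bare trail* if it repeats no edge and all its inner vertices have degree two.

Throughout, $N$ is large, the positive constants $C,c$ do not depend on $N$, and

$$
\ell=\lfloor\sqrt{\log N}\rfloor,\qquad L=N^{3/4},\qquad \Lambda=e^{C\ell}. \tag{2.1}
$$

The constant in $\Lambda$ may change from line to line. Thus $\Lambda=N^{o(1)}$, and $\Lambda$ exceeds every fixed power of $\log N$.

### 2.1 Reduction of the trace to words

For oriented edges of the core of $X$, write $e\to f$ if $o(f)=o(\bar e)$ and $f\ne\bar e$. This relation is irreducible, because the core is connected and is not a cycle. A *word* is a sequence $u=e_1\dots e_n$ with $n=|u|\ge1$ and $e_1\to\dots\to e_n$. It is *cyclic* if also $e_n\to e_1$. Rotations of a word are not identified.

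Let $S_e(i,j)=\mathbf 1\{\sigma_e(i)=j\}$ and $S_u=S_{e_1}\cdots S_{e_n}$. The symbol $\mathrm{Tr}_0$ denotes the trace on functions with zero sum on every fibre. The following lemma is proved in the Appendix.

**Lemma 2.1.** *There are numbers $a_e=a_{\bar e}\in(0,1)$, $r_e>0$ and $\beta_e>0$, indexed by the oriented edges of the core, with the following properties.*

*(i) We have $r_e=a_e^2\sum_{f:\,e\to f}r_f$, and the numbers $\pi_e=r_er_{\bar e}/a_e^2$ sum to one. Put*

$$
\beta=\sum_e\pi_e\beta_e,\qquad \kappa=\sum r_{e}r_{e'}r_{e''},\qquad \gamma=\beta^2\kappa^{-4/3}, \tag{2.2}
$$

*where the second sum runs over ordered triples of distinct oriented edges with a common origin.*

*(ii) Put $a_u=\prod_i a_{e_i}$ and $\beta_u=\sum_i\beta_{e_i}$. There are deterministic numbers $m_s$ and $b_s(u)$ such that*

$$
\mathrm{Tr}_0(A_N/\rho)^s=(N-1)m_s+\sum_{u\ \mathrm{cyclic},\ |u|\le s}b_s(u)\,a_u\,\mathrm{Tr}_0S_u, \tag{2.3}
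$$

*and $m_s\sim(2\sqrt\pi)^{-1}(\gamma\rho/s)^{3/2}$ as $s\to\infty$.*

*(iii) We have $0\le b_s(u)\le Cs^{-1/2}e^{-c|u|^2/s}$. For fixed $R$, uniformly in $|u|\le R\sqrt s$,*

$$
b_s(u)=\frac{\beta_u}{|u|}\cdot\frac{e^{-\rho\beta_u^2/4s}}{2\sqrt{\pi s/\rho}}+o(s^{-1/2}). \tag{2.4}
$$

Iterating the relation in (i), we obtain

$$
\sum_{|u|=n}a_u^2\le C\qquad\text{for all }n\ge 1, \tag{2.5}
$$

where the sum runs over all words of length $n$.

### 2.2 Walks and graphs of walks

Let $\mathcal K$ be the graph on $V\times[N]$ that contains all possible edges of a lift. Its oriented edges are the triples $(e,i,j)$, the reverse of $(e,i,j)$ being $(\bar e,j,i)$. We call $e$ the *color* of this edge. Two distinct edges *conflict* if they can be oriented so as to have the same origin and the same color. A subgraph without conflicts is a *partial lift*. For an edge $\epsilon$ of $\mathcal K$, let $I_\epsilon=\mathbf 1\{\epsilon\in X_N\}$.

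A *walk* is a closed path in $\mathcal K$ whose colors form a cyclic word. Its initial vertex is its *root*. Projecting each factor of $S_u$ off the constants gives

$$
\mathrm{Tr}_0S_u=\sum_{w\text{ with colors }u}\ \prod_{\text{steps }\epsilon\text{ of }w}(I_\epsilon-1/N). \tag{2.6}
$$

Fix $k\ge1$ and consider a system $\mathbf w=(w_1,\dots,w_k)$ of walks of total length $n\le L$. Let $\Gamma$ be the graph formed by their edges, and let $m_\epsilon$ be the total number of passages of $\epsilon$. An edge inherits the number $a_\epsilon$ from its color, and we put $a_{\mathbf w}=\prod_\epsilon a_\epsilon^{m_\epsilon}$.

All degrees in $\Gamma$ are at least two. No conflict occurs at a vertex of degree two, since the colors do not backtrack. Let $\deg^*x$ be the degree of $x$ plus the number of walks rooted at $x$. The vertices with $\deg^*x\ge3$ are called *nodes*. They cut $\Gamma$ into bare trails, called *chains*. The multiplicity $m_\epsilon$ is constant along a chain. We denote by $\Gamma_1,\Gamma_2,\Gamma_3$ the unions of the chains of multiplicity one, two, and at least three.

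**Definition 2.1.** *A chain is short if its length is at most $3\ell$. It is regular if it has multiplicity two and is not short. The excess $g$ and the defect $d$ of $\mathbf w$ are*

$$
g=|\Gamma|-\#\{\text{vertices of }\Gamma\},\qquad d=\#\{\text{non-regular chains}\}+\sum_{\text{nodes }x}(\deg^*x-3).
$$

Counting the ends of chains shows that there are $3g+k-\sum_x(\deg^*x-3)$ chains. Hence

$$
\#\{\text{regular chains}\}=3g+k-d. \tag{2.7}
$$

### 2.3 Knots

We fix an integer $\ell_0\ge0$, which will be a lower bound for the girth. The choice $\ell_0=0$ imposes no restriction.

**Definition 2.2.** *A knot is a connected graph, other than a cycle, with all degrees at least two and no bare trail longer than $\ell$. A graph is forbidden if it is a knot with at most $L$ edges or a cycle of length at most $\ell_0$. We put $\chi(Y)=1$ if the lift $Y$ has no forbidden subgraph, and $\chi(Y)=0$ otherwise. Let $\Omega_N=\{\chi(X_N)=1\}$.*

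Let $U$ be a set of vertices. A set $F$ of $m$ edges is an *$(m,h)$-extension* of $U$ if every component of $F$ meets $U$, and $F$ has exactly $m-h$ vertices outside $U$, each of degree at least two in $F$.

**Lemma 2.2.** *Let $T$ be a partial lift with $|T|\le L$, and let $Y$ be the random lift conditioned to contain $T$. Suppose that $U$ has at most $n$ vertices and $m\le4L$. The probability that $Y\setminus T$ contains an $(m,h)$-extension of $U$ is at most*

$$
C^m\binom{Dn+h}{h}\Big(\frac{n+m}{N}\Big)^h. \tag{2.8}
$$

*Proof.* A given set of $m$ edges outside $T$ lies in $Y$ with probability at most $(2/N)^m$. It remains to count the extensions that are partial lifts.

Regard the vertices of $U$ as visited, and run through the pairs (vertex of $U$, outgoing color) in a fixed order. Whenever a pair carries an unexplored edge of $F$, start a depth-first search along it, without continuing through visited vertices. Exactly $h$ edges lead to visited vertices. Each search contains such an edge, because the vertices outside $U$ have degree at least two. The starting pairs can therefore be chosen in at most $\binom{Dn+h}{h}$ ways.

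The sets of colors at the new vertices and the positions of the $h$ exceptional edges give at most $C^m$ choices. The endpoints give at most $N^{m-h}(n+m)^h$ choices. $\diamond$

**Lemma 2.3.** *The probability that $X_N$ contains a knot with at most $L$ edges tends to zero. Moreover, $\liminf\mathbf P(\Omega_N)>0$.*

*Proof.* A knot with $m$ edges and $m-h$ vertices has $h\ge1$. It consists of at most $3h$ bare trails, so $m\le3h\ell$. It is an $(m,h+1)$-extension of any of its vertices. Summing (2.8) over this vertex and over $m\le\min(3h\ell,L)$ gives the bound $\sum_{h\ge1}(\Lambda L/N)^h=o(1)$.

A given partial lift with a bounded number $m$ of edges occurs with probability $(1+o(1))N^{-m}$. A union of distinct cycles that are not vertex-disjoint has more edges than vertices. Hence the factorial moments of the number of cycles of length at most $\ell_0$ converge to those of a Poisson variable with finite mean. This proves the second assertion. $\diamond$

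### 2.4 Pivotal edges

Let $\Gamma$ be the graph of a system of total length $n\le L$. Let $S\subset\Gamma$ be a set of edges that conflict with no edge of $\Gamma$, and let $T\subset\Gamma\setminus S$ be a partial lift. Denote by $Y$ the random lift conditioned to contain $T$.

For $R\subset S$ we force the edges of $R$ into $Y$ as follows. Consider one color from each pair $\{e,\bar e\}$, and let $\sigma$ be its permutation. View the edges of this color as pairs $(i,j)$.

- If $(i,j)\in R$, send $i$ to $j$.
- For any other $i$, start from $j=\sigma(i)$. As long as $(i',j)\in R$ for some $i'$, replace $j$ by $\sigma(i')$. Send $i$ to the final value of $j$.

By injectivity the procedure terminates and defines a permutation. We obtain a lift $Y^R\supset T\cup R$. The construction commutes with the permutations of those values $j$ that are not used by $T\cup R$. These act transitively on the possible results. Hence *$Y^R$ is uniform among the lifts containing $T\cup R$.*

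**Definition 2.3.** *An edge $\epsilon\in S$ is pivotal for $Y$ if $\chi(Y^{R\cup\{\epsilon\}})\ne\chi(Y^{R\setminus\{\epsilon\}})$ for some $R\subset S$. We denote the number of pivotal edges by $\Pi$.*

The next lemma is the main result of this section.

**Lemma 2.4.** *Let $b$ be the number of short chains of $\Gamma$. For every fixed $K\ge1$,*

$$
\mathbf E\,K^{\Pi}\le\Lambda^b\big(e^{\Lambda n^2/N}+N^{-1/4}\big). \tag{2.9}
$$

*Proof.* Call an edge of $Y\setminus\Gamma$ a *link* if both its endpoints lie in $\Gamma$. Call a subgraph of $Y\cup\Gamma$ *heavy* if all its degrees are at least two and each of its bare trails without links has length at most $3\ell$. A union of heavy graphs is heavy, because a bare trail of the union is a bare trail of one of them.

*I. Forbidden graphs produce heavy graphs.* The procedure above represents every edge of $Y^R$ by a non-backtracking path in $Y\cup R$. This path is a single edge, or it alternates between $Y$ and $R$, with its first and last edges in $Y$. In the second case its $Y$-edges conflict with edges of $S$, so they do not belong to $\Gamma$. All of them except possibly the first and the last are links. Thus a part of a representing path without links has at most three edges.

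Let $F\subset Y^R$ be forbidden, and let $F^*$ be the union of the paths representing its edges. Then $|F^*|\le|F|+2|S|\le3L$. A subdivision of $F$ maps onto $F^*$. This map is injective on the oriented edges leaving any given vertex, because a representing path does not backtrack and begins with the color of the edge it represents. Therefore all degrees of $F^*$ are at least two, and every bare trail of $F^*$ lifts to a bare trail of the subdivision. Such a trail consists of at most $\ell$ parts of representing paths. Hence $F^*$ is heavy.

If $F^*$ avoids both endpoints of $\epsilon\in S$, the construction of the edges of $F$ never asks whether $\epsilon\in R$. Then $F$ survives when $\epsilon$ is added to $R$ or removed from it. So every pivotal edge has an endpoint in some $F^*$.

Consider the graphs $F^*$ that meet $\Gamma$, for all $R$ and all forbidden $F\subset Y^R$. Add them one by one, and stop when none is left or when the union has more than $L$ edges. Since $|S|\le L$, we obtain a heavy graph $H$, possibly empty, all of whose components meet $\Gamma$, such that

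$$
|H|\le4L,\qquad \Pi\le D|H|. \tag{2.10}
$$

*II. The size of $H$.* The set $H'=H\setminus\Gamma$ is an $(m,h)$-extension of the vertex set of $\Gamma$, where $m=|H'|$ and

$$
2h=\sum_{x\notin\Gamma}(\deg_{H'}x-2)+\sum_{x\in\Gamma}\deg_{H'}x.
$$

Both sums run over vertices of $H'$. Cut $H$ at the nodes of $\Gamma$, at the vertices of $\Gamma$ touched by $H'$, and at the vertices of degree at least three outside $\Gamma$. The pieces are bare trails, and each link is a piece by itself. So every piece has length at most $3\ell$.

At most $3h$ pieces lie in $H'$. A piece in $\Gamma$ is either a whole short chain, or ends at an inner vertex of a chain touched by $H'$. There are at most $4h$ pieces of the last kind. Therefore

$$
m\le|H|\le3\ell(7h+b). \tag{2.11}
$$

*III. Summation.* By (2.10) and (2.11), $K^\Pi\le\Lambda^{h+b}$. The case $h=0$ contributes at most $\Lambda^b$. For $h\ge1$ we apply Lemma 2.2, noting that the sum of $C^m$ over the range (2.11) is at most $\Lambda^{h+b}$.

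If $h\le n$, then $n+m\le25\ell n$ and $\binom{Dn+h}h\le(Cn)^h/h!$. The contribution is at most $\Lambda^b(\Lambda n^2/N)^h/h!$. If $h>n$, the binomial coefficient is at most $C^h$, and the contribution is at most $\Lambda^b(\Lambda L/N)^h$. Summing over $h$ proves (2.9). $\diamond$

## 3 Estimates of the set of walks

### 3.1 The weight of a system of walks

The weight of $\mathbf w$ is

$$
Q(\mathbf w)=\mathbf E\Big\{\chi(X_N)\prod_{\epsilon\in\Gamma}(I_\epsilon-1/N)^{m_\epsilon}\Big\}.
$$

**Lemma 3.1.** *(i) For $n\le L$,*

$$
|Q(\mathbf w)|\le C\Lambda^d\,e^{n^2/N^{5/6}}\,N^{-|\Gamma|}\,(2D)^{-|\Gamma_1|}\sum_{F}\ \prod_{\epsilon\in\Gamma_3\setminus F}N^{1-m_\epsilon}, \tag{3.1}
$$

*where $F$ runs over the partial lifts in $\Gamma_3$ that contain no knot.*

*(ii) If $d=0$ and $n=O(N^{1/3})$, then, uniformly in $\mathbf w$,*

$$
N^{|\Gamma|}Q(\mathbf w)=\mathbf P(\Omega_N)\,\mathbf 1\{\Gamma\text{ is a partial lift}\}+o(1). \tag{3.2}
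$$

*Proof.* (i) Let $S$ consist of the edges of $\Gamma_1$ that conflict with no edge of $\Gamma$. Only the first and last edges of a chain can have conflicts, so $|\Gamma_1\setminus S|\le2d$. For the edges outside $S$ use

$$
(I_\epsilon-1/N)^m=\alpha_mI_\epsilon+(-1/N)^m,\qquad 0\le\alpha_m\le1. \tag{3.3}
$$

This gives

$$
|Q(\mathbf w)|\le\sum_{T\subset\Gamma\setminus S}|\Delta_T|\prod_{\epsilon\in\Gamma\setminus(S\cup T)}N^{-m_\epsilon},\qquad
\Delta_T=\mathbf E\Big\{\chi(X_N)\prod_{T}I_\epsilon\prod_{S}(I_\epsilon-1/N)\Big\}. \tag{3.4}
$$

Here $\Delta_T=0$ unless $T$ is a partial lift without knots.

Introduce variables $Z_e=Z_{\bar e}$, independent of each other and of the lift, such that $N/Z_e$ has the Gamma distribution with shape $N+1$. Then $\mathbf EZ_e^t=N^t(N-t)!/N!$ for integers $t\le N$. Let $Z_\epsilon$ be the variable of the color of $\epsilon$. For every partial lift $T'$,

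$$
\mathbf P\{T'\subset X_N\}=N^{-|T'|}\,\mathbf E\prod_{T'}Z_\epsilon.
$$

Expanding the product over $S$ and using the coupling of Section 2.4, we obtain

$$
\Delta_T=N^{-|T|-|S|}\,\mathbf E\Big\{\prod_TZ_\epsilon\sum_{R\subset S}(-1)^{|S\setminus R|}\chi(Y^R)\prod_RZ_\epsilon\Big\}.
$$

A non-pivotal edge can be summed out exactly and gives the factor $Z_\epsilon-1$. A pivotal edge costs at most $Z_\epsilon+1$.

Put $\delta=\max_e|Z_e-1|$ and $B=(1+\delta)^{2D}\ge1+2D\delta$. Then $|Z_\epsilon-1|\le B/(2D)$, $Z_\epsilon+1\le2B$ and $Z_\epsilon\le B$. Hence

$$
|\Delta_T|\le N^{-|T|-|S|}(2D)^{-|S|}\,\mathbf E(4D)^\Pi\ \mathbf EB^n.
$$

We have $1+|Z_e-1|\le\max(Z_e,Z_e^{-1})$, and $\mathbf EZ_e^{\pm t}\le e^{t^2/N}$ for integers $0\le t\le N/2$. Thus $\mathbf EB^n\le Ce^{Cn^2/N}$. Lemma 2.4 bounds the other expectation, with $b\le d$.

It remains to sum over $T$ in (3.4). After the factor $N^{-|\Gamma|}$ is taken out, the choices in $\Gamma_1\setminus S$ give at most $4^d$. The choices in $\Gamma_2$ give at most $(1+1/N)^n\le C$. With $F=T\cap\Gamma_3$ we get (3.1).

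(ii) Apply (3.3), with $\alpha_2=1-2/N$, to all edges. Since $n^2/N\to0$, every partial lift $T\subset\Gamma$ occurs with probability $(1+o(1))N^{-|T|}$. The terms with $T\neq\Gamma$ therefore add up to $O(nN^{-|\Gamma|-1})$.

The term $T=\Gamma$ vanishes unless $\Gamma$ is a partial lift. In that case use Lemma 2.4 with $S=\Gamma$, no conditioning, $b=0$ and $K=2$. It gives $\mathbf P\{\Pi\ge1\}\le\mathbf E2^\Pi-1=o(1)$. Hence $\mathbf E\chi(Y^\Gamma)=\mathbf P(\Omega_N)+o(1)$, and (3.2) follows. $\diamond$

### 3.2 Paths in graphs without knots

Put $\eta=1/\log N$ and let $F\subset\Gamma_3$ be as in (3.1). Give the edges of $\Gamma_3$ the weights

$$
\hat a_\epsilon=(1+\eta)a_\epsilon\quad(\epsilon\in F),\qquad \hat a_\epsilon=2/N\quad(\epsilon\in\Gamma_3\setminus F).
$$

They are all bounded by a constant $\theta<1$. For vertices $x,y$ of $\Gamma$, let $\mathcal G(x,y)$ be the sum, over the non-backtracking paths in $\Gamma_3$ from $x$ to $y$, of the products of these weights. The empty path has weight one.

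**Lemma 3.2.** *The operator norm of $\mathcal G$ is at most $C\log^4N$.*

*Proof.* Let $\mathcal G_F$ be the same sum over the paths in $F$. The weighted adjacency matrix $B$ of $\Gamma_3\setminus F$ has norm at most $4L/N$. Entrywise, $\mathcal G\le\sum_{j\ge0}\mathcal G_F(B\mathcal G_F)^j$. It is therefore enough to bound $\mathcal G_F$.

*I. Cutting $F$ to a forest.* As long as the current graph has a non-empty core, choose a component of this core. If it is a cycle, cut one of its edges. Otherwise it has a bare trail longer than $\ell$, since it is not a knot, and we cut a middle edge of that trail. In both cases the other edges of the cycle or trail leave the core and are never cut. We end with a forest.

Each cut edge has two *ends*, attached to vertices of the forest. We claim that

$$
\text{two distinct ends at forest distance less than }\ell/3\text{ belong to the same edge.} \tag{3.5}
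$$

Indeed, extend the geodesic between the two ends by their cut edges. This gives a non-backtracking path. When the first of these edges was cut, both lay in the core, and so did the whole path. If that edge was the middle of a long trail, the geodesic contains half of the trail. If it lay on a cycle component, no other cut edge lies on the path. This proves (3.5).

*II. Paths in the forest.* We follow the proof of Haagerup's inequality [H]. Let $W(x,y)$ be the weight of the forest geodesic from $x$ to $y$, or zero if there is none. Write $W=\sum_{m\ge0}W_m$ according to the length of the geodesic. The bound $\|W_m\|\le L\theta^m$ shows that the terms with $m>C\log N$ have total norm at most $1/N$.

Root each tree. Let $U_i(x,z)=W(x,z)$ if $z$ is the $i$-th ancestor of $x$, and $U_i(x,z)=0$ otherwise. Entrywise,

$$
W_m\le\sum_{i+j=m}U_iU_j^{\mathsf T}. \tag{3.6}
$$

The matrix $U_i^{\mathsf T}U_i$ is diagonal. Since $F$ is a partial lift, distinct paths from $z$ have distinct color words. So (2.5) gives $\|U_i\|^2\le C(1+\eta)^{2i}\le C$ for $i\le C\log N$. It follows that $\|W\|\le C\log^2N$.

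Let $P$ be the incidence matrix with rows indexed by the ends and columns by the vertices. Then $\|P\|\le C$. Put $i_0=\lfloor\ell/7\rfloor$. By (3.5), at most two ends have the same $i_0$-th ancestor. The same diagonal computation gives $\|PU_i\|\le C\theta^{i_0}$ for $i_0\le i\le C\log N$. Hence (3.6) yields

$$
\sum_{m\ge\ell/3}\|PW_mP^{\mathsf T}\|\le C\theta^{i_0}\log^2N+C/N=o(1).
$$

Consider $K=PWP^{\mathsf T}-I$. By (3.5), the distances below $\ell/3$ give at most one non-zero entry in each row and each column of $K$, and this entry is at most one. Thus $\|K\|\le1+o(1)$.

*III. Restoring the cut edges.* Let $J$ exchange the two ends of each cut edge $\epsilon$ and multiply by $\hat a_\epsilon$. Then $\|J\|\le\theta$. Splitting a path at its passages through cut edges, we find

$$
\mathcal G_F=W+WP^{\mathsf T}J\sum_{j\ge0}(KJ)^j\,PW.
$$

Since $\|KJ\|\le\theta+o(1)$, the lemma follows. $\diamond$

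### 3.3 Walks with a given graph

We use an inequality of Marcus–Newman type [MN]. Suppose that a vertex $x$ occurs $i_x$ times in the list $x_1,\dots,x_m$ and $j_x$ times in the list $y_1,\dots,y_m$. For every matrix $B$,

$$
\big|\mathrm{per}\,[B(x_\mu,y_\nu)]_{\mu,\nu\le m}\big|\le\|B\|^m\prod_x\sqrt{i_x!\,j_x!}. \tag{3.7}
$$

Indeed, the permanent equals $m!\langle\phi,B^{\otimes m}\psi\rangle$, where $\phi$ and $\psi$ are the symmetrizations of $\bigotimes\delta_{x_\mu}$ and $\bigotimes\delta_{y_\nu}$. Moreover, $m!\|\phi\|^2=\prod i_x!$ and $m!\|\psi\|^2=\prod j_x!$.

**Lemma 3.3.** *Fix $\Gamma$, the roots and the partition into $\Gamma_1,\Gamma_2,\Gamma_3$. The sum of $a_{\mathbf w}|Q(\mathbf w)|e^{-n^2/N^{5/6}}$ over the corresponding systems with $n\le L$ is at most*

$$
C^{g+1}\Lambda^dN^{-|\Gamma|}\prod_{\text{nodes }x}(\deg x)!\ \prod_{\Gamma_1}\frac1{2D}\ \prod_{\Gamma_2}a_\epsilon^2\ \prod_{\Gamma_3}\frac{a_\epsilon^2}{1+\eta}. \tag{3.8}
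$$

*Proof.* Insert (3.1) and fix $F$. For $m\ge3$ we have

$$
a_\epsilon^m\le\frac{a_\epsilon^2}{1+\eta}\,\hat a_\epsilon^{\,m-2}\quad(\epsilon\in F),\qquad
a_\epsilon^mN^{1-m}\le\frac1N\cdot\frac{a_\epsilon^2}{1+\eta}\,\hat a_\epsilon^{\,m-2}\quad(\epsilon\in\Gamma_3\setminus F).
$$

Since $\sum_FN^{-|\Gamma_3\setminus F|}\le C$, it remains to prove

$$
\sum_{\mathbf w}\prod_{\Gamma_3}\hat a_\epsilon^{\,m_\epsilon-2}\le C^{g+1}\Lambda^d\prod_{\text{nodes }x}(\deg x)!. \tag{3.9}
$$

Run through $w_1,\dots,w_k$ in order. Call the first and the second passage of each chain *strands*, and add a strand of length zero at the root of each walk. The directions of the strands can be chosen in at most $C^{g+1}$ ways.

Given these directions, the system is determined by two pieces of data. The first is the permutation that sends each strand to the next strand of the same closed walk. The second is the collection of paths joining consecutive strands. These are non-backtracking paths in $\Gamma_3$, possibly empty, and together they pass each $\epsilon\in\Gamma_3$ exactly $m_\epsilon-2$ times.

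So the sum in (3.9), with given directions, is at most the permanent of $\mathcal G(x_\mu,y_\nu)$. Here $x_\mu$ is the final vertex of strand $\mu$, and $y_\nu$ is the initial vertex of strand $\nu$. At a node $x$ we have $i_x+j_x\le2\deg^*x$. Therefore

$$
\prod_x\sqrt{i_x!\,j_x!}\le\prod_x2^{\deg^*x}(\deg^*x)!\le C^{g+1}\prod_x(\deg x)!.
$$

The matrix $\mathcal G$ is the identity outside the vertices of $\Gamma_3$, so we may apply (3.7) to its two blocks separately. At most $2d$ nodes belong to $\Gamma_3$, and the sum of $\deg^*$ over them is at most $7d$. Hence $\|\mathcal G\|$ appears with exponent at most $7d$. Lemma 3.2 now gives (3.9). $\diamond$

### 3.4 Counting the graphs

Fix $c_0,C_0>0$ and put

$$
Z(g,d)=N^{-k/3}\sum_{\mathbf w}e^{-c_0n^2/N^{2/3}}a_{\mathbf w}|Q(\mathbf w)|.
$$

The sum runs over the systems with excess $g$, defect $d$ and length $n\le C_0N^{2/3}$.

**Lemma 3.4.** *We have*

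$$
Z(g,d)\le C^{g+1}(g+1)^{-g/2}\big(\Lambda\sqrt{g+1}\,N^{-1/3}\big)^d. \tag{3.10}
$$

*Proof.* Put $\mu=\sqrt{g+1}\,N^{-1/3}$. Since $g\le n$, we may assume that $\mu\le C$. Since $|\Gamma|\le n$,

$$
\exp\{-c_0n^2/N^{2/3}+n^2/N^{5/6}\}\le C^{g+1}e^{-\mu|\Gamma|}.
$$

We have to sum (3.8), multiplied by $e^{-\mu|\Gamma|}$, over all graphs.

Suppose that there are $v$ nodes and $h=v+g\le3g+k$ chains. Number the nodes, and number and orient the chains. This counts each graph $v!\,h!\,2^h$ times. The sum of $\prod_x(\deg x)!$ over all ways to attach the $2h$ ends of chains to the nodes is at most $(2h)!\binom{2h+v-1}{v-1}$. Including the choice of $v$, of the roots and of the types of the chains, we get a factor at most

$$
C^{g+1}\max_v\frac{(2h)!}{h!\,v!}\le C^{g+1}(g+1)^g.
$$

The labels of all vertices in $[N]$ give at most $N^{|\Gamma|-g}$ choices.

Finally we sum over the color word of each chain. By (2.5), a regular chain gives at most $C/\mu$, a short chain of $\Gamma_2$ at most $C\ell$, and a chain of $\Gamma_3$ at most $C/\eta$. A chain of $\Gamma_1$ gives at most $C\sum_mD^m(2D)^{-m}\le C$. Using (2.7), we obtain

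$$
Z(g,d)\le C^{g+1}(g+1)^gN^{-g-k/3}\mu^{-(3g+k-d)}\Lambda^d,
$$

which implies (3.10). $\diamond$

## 4 High moments and extreme eigenvalues of random lifts

Let $H_M$ be the $M\times M$ GOE matrix with off-diagonal variance $1/M$. Its largest eigenvalues, after the map $\lambda\mapsto M^{2/3}(\lambda-2)$, converge jointly to the Airy$_1$ point process $\xi_1>\xi_2>\dots$. The distribution function of $\xi_1$ is $F_1$ (see [TW, So]). We denote by $\xi^+$ and $\xi^-$ two independent copies of this process.

### 4.1 Main results and the scheme of the proof

Put $A_N^+=A_N$. If $q$ is constant and $X$ is not bipartite, we also admit the sign $-$ and put $A_N^-=2q-A_N$.

**Theorem 4.1.** *Let $q$ be normalized as in Section 2. Fix $t_1,\dots,t_k>0$ and admissible signs $\varsigma_1,\dots,\varsigma_k$. If $s_j$ are integers with $s_j\sim t_j\rho\gamma N^{2/3}$, then*

$$
\lim_{N\to\infty}\mathbf E\Big\{\prod_{j=1}^k\mathrm{Tr}_0\big(A_N^{\varsigma_j}/\rho\big)^{s_j}\ \Big|\ \Omega_N\Big\}=\mathbf E\prod_{j=1}^k\sum_{i\ge1}\exp\{t_j\xi_i^{\varsigma_j}\}. \tag{4.1}
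$$

The next two statements need no normalization of $q$.

**Theorem 4.2.** *Let $X$ be a finite connected graph with $|E|>|V|$, with arbitrary positive weights and an arbitrary real potential. Let $\gamma$ be given by (2.2). For every fixed $m$,*

$$
\big(\gamma N^{2/3}(\lambda_i-\rho)\big)_{i\le m}\ \longrightarrow\ (\xi_i^+)_{i\le m}\qquad\text{in distribution.} \tag{4.2}
$$

*Suppose that $q=0$ and $X$ is not bipartite, and let $\lambda_1'\le\lambda_2'\le\dots$ be the smallest new eigenvalues. Then $\big(\gamma N^{2/3}(-\lambda_i'-\rho)\big)_{i\le m}$ converges to $(\xi_i^-)_{i\le m}$, jointly with (4.2).*

*The same limits hold conditionally on the event that the girth of $X_N$ exceeds any fixed $\ell_0$.*

**Corollary 4.3.** *The probability that $X_N$ is a Ramanujan covering of $X$ tends to $F_1(0)^2\approx0.69$ if $X$ is not bipartite, and to $F_1(0)\approx0.83$ if it is. For every $\ell_0$ and all $N\ge N_0(X,\ell_0)$, there is a Ramanujan $N$-fold covering of $X$ of girth greater than $\ell_0$.*

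*Remarks.*

1. Theorem 4.2 covers the simple random walk, for which $p_e=(\deg o(e)\deg o(\bar e))^{-1/2}$. It also covers the bottom of the spectrum of the Laplacian, for which $p=1$ and $q_x=-\deg x$.

2. If $|E|\le|V|$, then $\rho$ equals the Perron eigenvalue of $X$ and every covering is Ramanujan. So the existence statement holds for all finite connected graphs.

3. We treat only the outer edges of the spectrum, and not the edges of its internal gaps. We also need $N$ to be large, so the conjecture of Bilu and Linial [BL] on two-fold coverings is not addressed.

*Scheme of the proof of Theorem 4.1.* Passing from $A_N^+$ to $A_N^-$ replaces each $S_e$ by $-S_e$, and so inserts $(-1)^{|u|}$ in (2.3). By Lemma 2.1, the first term of (2.3) tends to $(2\sqrt\pi\,t_j^{3/2})^{-1}$. It is therefore enough to find the joint moments of the second terms. By (2.6), their product has on $\Omega_N$ the expectation

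$$
\sum_{\mathbf w}a_{\mathbf w}Q(\mathbf w)\prod_{j=1}^k\varsigma_j^{|u_j|}b_{s_j}(u_j)=Z^{(1)}+Z^{(2)}+Z^{(3)}, \tag{4.3}
$$

where $u_j$ is the color word of $w_j$, and

- $Z^{(1)}$ is the sum over the systems with $d=0$;
- $Z^{(2)}$ is the sum over those with $d\ge1$ and $g\le N^{1/3}$;
- $Z^{(3)}$ is the sum over those with $d\ge1$ and $g>N^{1/3}$.

By Lemma 2.1(iii), the terms with given $g$ and $d$ have total absolute value at most $CZ(g,d)$, for suitable $c_0$ and $C_0$. We compute the limit of $Z^{(1)}$, show that the other two sums vanish, and identify the result with the limit for the GOE.

### 4.2 Limit of $Z^{(1)}$

Let $d=0$. Replacing each chain by a single edge and forgetting labels and colors, we obtain a *diagram* $\mathcal D$. This is a graph with $k$ rooted, cyclically non-backtracking closed paths that together pass each edge exactly twice. The roots are distinct and have degree two. The other $2g$ vertices have degree three, and there are $3g+k$ edges.

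There are finitely many diagrams for each $g$. They have no automorphisms, since the rooted paths cover all edges. The bound (3.10) with $d=0$ is summable in $g$, so we may treat each diagram separately.

Put $M=N/\kappa^2$, so that $s_j/\rho\sim t_j\beta^2M^{2/3}$. We may restrict the lengths of all chains to $[\delta M^{1/3},\delta^{-1}M^{1/3}]$. By (2.5), (3.1) and Lemma 2.1(iii), the error tends to zero with $\delta$, uniformly in large $N$.

Now use (3.2). The graph $\Gamma$ is a partial lift exactly when the colors leaving each node are distinct. Given the colors, there are $(1+o(1))N^{|\Gamma|-g}$ labellings, because $|\Gamma|^2/N\to0$. We are left with $\mathbf P(\Omega_N)N^{-g}$ times a sum over the color words $u$ of the chains, each weighted by $a_u^2$.

Consider the irreducible Markov chain with transition probabilities $\mathcal P(e,f)=a_e^2r_f/r_e$ for $e\to f$. Its stationary law is $(\pi_e)$. The sum of $a_u^2$ over the words of length $m$ with first edge $e$ and last edge $\bar f$ equals

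$$
r_er_f\,\mathcal P^{m-1}(e,\bar f)/\pi_{\bar f}. \tag{4.4}
$$

The ergodic theorem and the symmetry $\pi_e=\pi_{\bar e}$ allow us to replace $\beta_u$ by $\beta|u|$ in (2.4), whichever way a chain is passed. The factors $b_{s_j}$ then become smooth functions of the rescaled lengths.

As a function of $m$, the expression (4.4) is asymptotically periodic with mean $r_er_f$. Suppose first that the two walks passing each chain have the same sign. Summing over the lengths replaces (4.4) by $r_er_f$. A node of degree three then gives the factor $\kappa$. A root gives

$$
\sum_{e\ne f,\ o(e)=o(f)}r_er_f=\sum_er_er_{\bar e}/a_e^2=1.
$$

The total prefactor is $N^{-g}\kappa^{2g}M^{-k/3}=M^{-(3g+k)/3}$. The sum over the lengths is therefore a Riemann sum for

$$
J_{\mathcal D}=\int_{\mathbb R_+^{3g+k}}\prod_{j=1}^k\frac{e^{-y(j)^2/4t_j}}{2\sqrt{\pi t_j}}\,dy. \tag{4.5}
$$

Here $y(j)$ is the length of the $j$-th path when the edges of $\mathcal D$ have the lengths $y$.

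Suppose now that some chain is passed by two walks of opposite signs. It carries the additional factor $(-1)^m$. In this case $X$ has an odd cycle, so the period of $\mathcal P$ is odd. Then $(-1)^m$ times (4.4) has mean zero, and the contribution of the diagram tends to zero. We conclude that

$$
\lim_{N\to\infty}Z^{(1)}/\mathbf P(\Omega_N)={\sum_{\mathcal D}}'J_{\mathcal D}, \tag{4.6}
$$

where the sum runs over the diagrams in which no edge is shared by paths of opposite signs.

Any two edges at a vertex of a diagram are passed by a common path. So each diagram in (4.6) is a disjoint union of a diagram for the sign $+$ and a diagram for the sign $-$. The sum factorizes accordingly.

### 4.3 Estimates of $Z^{(2)}$ and $Z^{(3)}$

If $g\le N^{1/3}$, the last factor of (3.10) is at most $N^{-d/7}$. Hence

$$
|Z^{(2)}|\le CN^{-1/7}\sum_{g\ge0}C^{g+1}(g+1)^{-g/2}=o(1).
$$

If $g>N^{1/3}$, we use $d\le3g+k$ and $g\le C_0N^{2/3}$. This gives

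$$
|Z^{(3)}|\le\sum_{g>N^{1/3}}\big(\Lambda N^{-1/6}\big)^g=o(1).
$$

By Lemma 2.3, these estimates survive division by $\mathbf P(\Omega_N)$.

### 4.4 Comparison with the GOE

Let now $M$ be an integer tending to infinity, and let $s_j\sim4t_jM^{2/3}$ be even. By Wick's formula,

$$
\mathbf E\prod_j\mathrm{Tr}\Big(\frac{2+H_M}4\Big)^{s_j} \tag{4.7}
$$

is a sum over gluings of polygons. Each gluing has the weight $M^{-g}$, where $g$ is the number of edges minus the number of vertices.

A polygon that is glued by itself into a tree contributes $M$ times the corresponding moment of the semicircle law. This tends to $(2\sqrt\pi\,t_j^{3/2})^{-1}$, as does the first term of (2.3).

In the other components, remove the hanging trees. A rooted face with $n$ remaining sides arises from an $m$-gon with the weight $\binom m{(m-n)/2}$. This is $m/n$ times the number of sequences of $n$ plane trees with $(m-n)/2$ edges. After the binomial expansion of $((2+H_M)/4)^s$, the total weight of this face is

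$$
[z^n]\Big(\frac{2+z+z^{-1}}4\Big)^s=4^{-s}\binom{2s}{s-n}.
$$

This is at most $Cs^{-1/2}e^{-cn^2/s}$, and it is asymptotic to $(\pi s)^{-1/2}e^{-n^2/s}$ for $n=O(\sqrt s)$.

A reduced gluing is determined by its graph and its boundary paths, which do not backtrack and pass each edge twice. So the count in (3.9) and Lemma 3.4 applies, with $\Gamma=\Gamma_2$ and without colors, and gives the bound (3.10) again. Only $d=0$ survives. Conversely, every diagram is a gluing, since at a vertex of degree two or three the turns of the paths arrange the edges in a single cycle. Its contribution tends to $J_{\mathcal D}$. Thus (4.7) has the same limit as the left side of (4.1) with all signs equal.

Each trace in (4.7) has the form $\sum_ie^{t\xi_i^M}$, where $t\to t_j$ and the largest points $\xi^M_i$ converge to the Airy$_1$ process. We have just seen that all moments of these sums stay bounded, for every $t>0$. Also,

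$$
\sum_{\xi_i^M<-R}e^{t\xi_i^M}\le e^{-tR/2}\sum_ie^{t\xi^M_i/2}.
$$

By uniform integrability, (4.7) tends to $\mathbf E\prod_j\sum_ie^{t_j\xi_i}$. Together with the factorization of (4.6), this proves Theorem 4.1. $\diamond$

### 4.5 From moments to eigenvalues

*Proof of Theorem 4.2.* We use the argument of [So]. Normalize $q$, condition on $\Omega_N$, and map each new eigenvalue $\lambda$ of $A_N^\pm$ to the point $\rho\gamma N^{2/3}\log(\lambda/\rho)$. The left side of (4.1) is the Laplace transform of a joint moment measure of these point processes, evaluated at the points $s_j/(\rho\gamma N^{2/3})$. By convexity, the convergence holds locally uniformly on $(0,\infty)^k$.

The continuity theorem shows that the moment measures, weighted by $e^{y_1+\dots+y_k}$, converge weakly. The Airy$_1$ process has no fixed atoms. Hence all joint moments of the numbers of points in half-lines $(y,\infty)$ converge.

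The limiting numbers have finite exponential moments. Indeed, by [FR], every second point of the union of independent GOE spectra of sizes $M$ and $M+1$, with equal entry variances, forms a GUE spectrum. So the Airy$_1$ count is stochastically dominated by one plus twice the Airy$_2$ count. The latter is a sum of independent Bernoulli variables with finite mean.

The counts therefore converge jointly in distribution, and so do the largest points. Expanding the logarithm gives the stated limits conditionally on $\Omega_N$. By Lemma 2.3, this conditional law and the law conditioned on girth greater than $\ell_0$ are at total variation distance $o(1)$. The case $\ell_0=0$ is the unconditional statement. $\diamond$

*Proof of Corollary 4.3.* The covering is Ramanujan exactly when $\lambda_1\le\rho$ and $-\lambda_1'\le\rho$. For bipartite $X$ these events coincide. Otherwise they are asymptotically independent. Each has limiting probability $F_1(0)>0$, also under the condition on the girth. $\diamond$

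## 5 Examples

Let $X$ be $D$-regular with $D\ge3$, and consider the adjacency matrix. Then $\rho=2\sqrt{D-1}$, and the formulas of the Appendix give

$$
a_e^2=\frac1{D-1},\qquad r_e^2=\frac1{|V|D(D-1)},\qquad\kappa=(D-2)r_e,\qquad\beta^2=\frac1{\sqrt{D-1}}.
$$

Therefore

$$
\gamma N^{2/3}=\frac1{\sqrt{D-1}}\Big(\frac{D(D-1)}{(D-2)^2}\,|V|N\Big)^{2/3}.
$$

This agrees with the scale found in [HMY] for uniform regular graphs on $|V|N$ vertices. Taking $X=K_{D+1}$ in Corollary 4.3, we obtain non-bipartite Ramanujan graphs of every degree $D\ge3$ and of arbitrarily large girth.

For an irregular example, let $X$ be $K_4$ with one edge removed. Its eigenvalues are $(1\pm\sqrt{17})/2$, $0$ and $-1$. Since $\rho\ge2$, all of them except the Perron eigenvalue lie in $[-\rho,\rho]$. By Corollary 4.3, about $69\%$ of its large lifts have the same property.

The condition $\Omega_N$ cannot be omitted from Theorem 4.1. With probability $N^{-|E|}$, all permutations fix the point $1$. Then $X_N$ has a copy of $X$ as a component, and the top eigenvalue of $X$ is also a new eigenvalue. It is larger than $\rho$, so the unconditional moments grow exponentially in $N^{2/3}$.

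## 6 Appendix

We prove Lemma 2.1. The square-root singularity below is known from the work of Lalley [L] and of Nagnibeda and Woess [NW]. We derive it because we need an exact relation between its coefficients.

*I. Resolvents on the tree.* Let $G_x(z)$ be the diagonal element of $(z-\tilde A)^{-1}$ at a lift of $x$. For an oriented edge $e$ with endpoint $y=o(\bar e)$, delete a lift of $e$ and keep the half-tree that contains its endpoint. Let $\zeta_e(z)$ be $p_e$ times the diagonal element of the resolvent of this half-tree at that endpoint. These functions are analytic outside $[0,\rho]$. Since $q>0$, their series in $1/z$ have positive coefficients.

The finite trees that hang from the core have their spectra strictly below $\rho$. For a core vertex $y$, put $\varphi_y(z)=z-q_y-\sum_fp_f\zeta_f(z)$, where $f$ runs over the edges from $y$ into these trees. This function is analytic near $\rho$, and $\varphi_y'\ge1$ on $[\rho,\infty)$. From now on, all edges belong to the core. The Schur complement formula gives, with $y=o(\bar e)$,

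$$
\frac{p_e}{\zeta_e}=\varphi_y-\sum_{f:\,e\to f}p_f\zeta_f,\qquad
\frac1{G_y}=\varphi_y-\sum_{o(f)=y}p_f\zeta_f=\frac{p_e(1-\zeta_e\zeta_{\bar e})}{\zeta_e}. \tag{6.1}
$$

It also shows that $\sum_{x\in V}G_x-\sum_{y\in\mathrm{core}}\varphi_y'G_y$ is analytic near $\rho$.

By (6.1), $\zeta_e/\zeta_{\bar e}=G_{o(\bar e)}/G_{o(e)}$. Hence, for a cyclic word $u$,

$$
\zeta_u:=\prod_i\zeta_{e_i}=\prod_i\zeta_{\bar e_i}. \tag{6.2}
$$

For $z>\rho$ the functions $\zeta_e$ are positive and decreasing. By the first equation of (6.1), they have finite limits at $\rho$. Define $a_e=(\zeta_e(\rho)\zeta_{\bar e}(\rho))^{1/2}$. Then $a_e\le1$, and $\zeta_u(\rho)=a_u$ for cyclic $u$.

Let $\mathcal M(z)$ be the matrix with entries $\zeta_e(z)^2\mathbf 1\{e\to f\}$. Differentiating (6.1) shows that, for $z>\rho$, it strictly decreases every coordinate of the positive vector $(-p_e\zeta_e')$. So the Perron root of $\mathcal M(\rho)$ is at most one.

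If it were smaller than one, the implicit function theorem would continue all $\zeta_e$ real-analytically across $\rho$. All $G_x$ would be meromorphic there, and $\rho$ would be an eigenvalue of $\tilde A$. A top eigenvalue is simple and has a positive eigenvector. This vector would be invariant under the infinite deck group, which is impossible in $\ell^2$. So the Perron root equals one.

By (6.2), the matrix $(a_e^2\mathbf 1\{e\to f\})$ has the same traces of powers as $\mathcal M(\rho)$, and hence the same Perron root. Its normalized Perron vector is the vector $r$ of (i). If $a_e=1$ for one edge, then by (6.1) the functions $G_y$ at its endpoints blow up at $\rho$. By connectedness, all $a_e$ then equal one. The Perron root would exceed one, because the core is not a cycle. Thus $a_e<1$, and all $G_y(\rho)$ are finite.

*II. The singularity at $\rho$.* Put

$$
\omega_e=\frac{a_e^2}{1-a_e^2},\qquad v_e(z)=\omega_e\Big(1-\frac{\zeta_e(z)}{\zeta_e(\rho)}\Big),\qquad R_y=\sum_{o(e)=y}r_e.
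$$

Subtract from the first equation of (6.1) its value at $\rho$, and multiply by $G_y(\rho)$. The result is

$$
\frac{v_e}{a_e^2(1-v_e/\omega_e)}-\sum_{f:\,e\to f}v_f=G_y(\rho)\big(\varphi_y(z)-\varphi_y(\rho)\big). \tag{6.3}
$$

The linear part of the left side has the one-dimensional kernel spanned by $(r_e)$, and its left null vector is $(r_{\bar e})$. Using $r_{\bar e}/a_e^2=R_{o(e)}-r_e$, we compute the corresponding quadratic coefficient:

$$
\sum_e\frac{r_{\bar e}r_e^2}{a_e^2\omega_e}=\sum_er_e(R_{o(e)}-r_e)^2-\sum_er_e^2(R_{o(e)}-r_e)=\kappa>0. \tag{6.4}
$$

Put $\Theta=\sum_y\varphi_y'(\rho)G_y(\rho)R_y>0$. By the implicit function theorem, the solutions of (6.3) near $(0,\rho)$ form an analytic curve

$$
v=\varepsilon r+O(\varepsilon^2),\qquad z-\rho=(\kappa/\Theta)\varepsilon^2+O(\varepsilon^3).
$$

Since $v>0$ for $z>\rho$, the parameter $\varepsilon$ is an analytic function of $\sqrt{z-\rho}$ with derivative $\alpha=(\Theta/\kappa)^{1/2}$ at zero. Define $\beta_e=\alpha r_e/\omega_e$. Then (6.4) gives $\beta=\alpha\kappa$, so that

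$$
\gamma=\Theta\kappa^{-1/3},\qquad\gamma^{3/2}=\alpha\Theta.
$$

The second equation of (6.1) gives $G_y(\rho)/G_y(z)=1+\sum_{o(f)=y}v_f+O(z-\rho)$. We obtain

$$
\frac{\zeta_e(z)}{\zeta_e(\rho)}=e^{-\beta_e\sqrt{z-\rho}+O(z-\rho)},\qquad
\sum_{x\in V}G_x(z)=\mathrm{const}-\gamma^{3/2}\sqrt{z-\rho}+O(z-\rho). \tag{6.5}
$$

*III. The trace formula.* Expand $\mathrm{Tr}_0A_N^s$ over closed paths of $s$ steps in $X$. A step either crosses an edge, with weight $p_e$, or stays at a vertex, with weight $q_x$. The contractible paths give $(N-1)\rho^sm_s$, where $m_s=\rho^{-s}[z^{-s-1}]\sum_xG_x(z)$.

Extend any other path periodically and lift it to the tree. The lift travels along the axis of a deck transformation, of translation length $n$, say. In each period it makes exactly $n$ first visits to vertices of the axis. Started at one of these instants, the path is a concatenation of first-passage paths along a cyclic word $u$ of length $n$. Every such concatenation arises in this way, and its permutation is conjugate to $S_u$.

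The first-passage paths along $e$ have the generating function $\zeta_{\bar e}$. Counting the pairs (path, instant of first visit) in two ways and using (6.2), we get (2.3) with

$$
b_s(u)=\frac sn\,\rho^{-s}\,[z^{-s}]\frac{\zeta_u(z)}{a_u}
=\frac s{2\pi i\,n}\oint\Big(\frac z\rho\Big)^s\frac{\zeta_u(z)}{a_u}\,\frac{dz}z. \tag{6.6}
$$

*IV. Asymptotics.* Let $n\le R\sqrt s$. Contract the contour to the circle $|z|=\rho-\delta$ and the two sides of $[\rho-\delta,\rho]$, with a small fixed $\delta$. The circle contributes $O(sC^ne^{-cs})$. By (6.5), the segment contributes

$$
\frac s{\pi\rho n}\int_0^\delta\Big(1-\frac x\rho\Big)^{s-1}\Big(\sin(\beta_u\sqrt x)+O(nxe^{Cnx})\Big)\,dx.
$$

The formula

$$
\int_0^\infty e^{-\tau x}\sin(y\sqrt x)\,dx=\frac{\sqrt\pi\,y}{2\tau^{3/2}}\,e^{-y^2/4\tau}
$$

now gives (2.4). It also gives the upper bound in (iii) for $n\le\sqrt s$. The same contour and the second expansion in (6.5) give the asymptotics of $m_s$.

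Finally, let $\sqrt s\le n\le s$. For $0\le y\le1$ and $|\vartheta|\le\pi$,

$$
|\zeta_e(\rho e^{y+i\vartheta})|\le\zeta_e(\rho)\exp\{-c(\sqrt y+\sqrt{|\vartheta|})\}.
$$

Near $\rho$ this follows from (6.5). Elsewhere it follows from the positivity of the coefficients and compactness. Integrating over $|z|=\rho e^y$ in (6.6), we find $b_s(u)\le Csn^{-3}e^{sy-cn\sqrt y}$. The choice $y=c_1n^2/s^2$ with a small $c_1$ completes the proof of (iii). Lemma 2.1 is proved. $\diamond$
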